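\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\e}{\varepsilon}
\newcommand{\im}{\mathrm{i}}
\newcommand{\ed}{\mathsf{e}}
\newcommand{\diam}{\operatorname{diam}}

\title{Equivariant $L_p$ compression beyond uniform smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\alpha_p^\#(G)$ be the equivariant $L_p$ compression exponent of a finitely generated group $G$, and let $2<p<\infty$. A theorem of Naor and Peres gives $\alpha_p^\#(G)\le\frac12$ when $G$ is non-amenable. We improve this to the sharp bound $\alpha_p^\#(G)\le\frac1p$ when $G$ contains an infinite subgroup with property (T), which answers their question on hyperbolic groups. In fact, property (T) holds if and only if the $p$th moment of every $L_p$-valued cocycle grows at most linearly along the simple random walk. We then show that property (T) cannot be replaced by the failure of the Haagerup property: there is a finitely generated group which satisfies $\alpha_p^\#(G)=\frac12$ for every $2<p<\infty$, and yet has no coarse embedding into Hilbert space.
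\end{abstract}

\section{Introduction}

Throughout, $G$ is an infinite group with a finite symmetric generating set $S$, word metric $d_G$ and word length $|x|=d_G(x,e)$. A \emph{cocycle} with values in a Banach space $X$ is a map $f:G\to X$ such that $f(xy)=f(x)+\pi(x)f(y)$ for some action $\pi$ of $G$ on $X$ by linear isometries. Cocycles are Lipschitz. The \emph{equivariant compression exponent} $\alpha_X^\#(G)$ is the supremum of those $\alpha\ge0$ for which some cocycle satisfies $\|f(x)\|\gtrsim|x|^\alpha$, and we abbreviate $\alpha_p^\#(G)=\alpha^\#_{L_p}(G)$. Let $\{W_t\}_{t=0}^\infty$ be the simple random walk on $G$ with $W_0=e$, and let $\beta^*(G)$ be the supremum of those $\beta$ such that $\E|W_t|\gtrsim t^\beta$ for some choice of $S$.

Extending a theorem of Guentner and Kaminker~\cite{GK}, Naor and Peres~\cite[Theorem 1.1]{NP} proved that $\alpha_X^\#(G)\le 1/(q\beta^*(G))$ if $X$ has modulus of smoothness of power type $q$. The power type of $L_p$ is $\min\{p,2\}$, so for non-amenable $G$ and $2\le p<\infty$ their theorem reads
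\begin{equation}\label{eq:NP}
\alpha_p^\#(G)\le\frac12 .
\end{equation}
Free groups attain this bound. For a general hyperbolic group, Yu's construction~\cite{Yu} gives $\alpha_p^\#(G)\ge\frac1p$ when $p$ is large, and Question 7.7 of~\cite{NP} asks whether every hyperbolic group has $\alpha_p^\#(G)\ge\frac12$ for some $p\ge1$. The same gap appears in the recent work of L\'opez Neumann and Paucar~\cite[Theorem D]{LP}. They show that an unbounded $L_p$-valued cocycle of a group with Kazhdan's property (T) satisfies
\begin{equation}\label{eq:LP}
\big(\E\|f(W_t)\|_p^p\big)^{1/p}\gtrsim t^{1/p}
\qquad\text{and}\qquad
\big(\E\|f(W_t)\|_p^2\big)^{1/2}\lesssim t^{1/2}.
\end{equation}
Our first result closes the gap. For these groups the bound $1/(p\beta^*(G))$ persists past $p=2$.

\begin{thm}\label{thm:T}
If $G$ contains an infinite subgroup with property (T), then for every $2<p<\infty$,
$$\alpha_p^\#(G)\le\frac1p .$$
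\end{thm}

By Yu's theorem, equality holds for every hyperbolic group with property (T) and all large $p$. For $1\le p\le2$ all $L_p$-valued cocycles of such a group are bounded~\cite{BFGM}, so the question of Naor and Peres has a negative answer. Theorem~\ref{thm:T} follows from a random walk inequality, proved in Section~\ref{sec:T}, which matches the lower bound in~\eqref{eq:LP} and characterizes property (T).

Since $\alpha_p^\#(G)\ge\alpha_2^\#(G)$ for every group~\cite[Lemma 2.3]{NP}, Theorem~\ref{thm:T} suggests that compression larger than $\frac1p$ always has a Hilbertian source. The statement one would like is that $\alpha_p^\#(G)>\frac1p$ implies the Haagerup property, i.e., the existence of a proper cocycle into Hilbert space. Our second result shows that this is false, even for the largest exponent that~\eqref{eq:NP} allows, and even if equivariance is dropped from the conclusion. Recall that a \emph{coarse embedding} of $G$ is a Lipschitz map $\phi$ such that $\|\phi(x)-\phi(y)\|\to\infty$ as $d_G(x,y)\to\infty$.

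\begin{thm}\label{thm:example}
There is a finitely generated group $G$ which has no coarse embedding into Hilbert space, and such that
$$\alpha_p^\#(G)=\frac12\qquad\text{for every }2<p<\infty .$$
\end{thm}

Thus $\alpha_p^\#(G)$ can jump from $0$ to $\frac12$ at $p=2$. Brieussel and Zheng~\cite{BZ} found a solvable group with $\alpha_p^\#(G)>\alpha_2^\#(G)>0$ for $p>2$. Johnson and Randrianarivony~\cite{JR} showed that $\ell_p$, $p>2$, does not embed coarsely into Hilbert space. As far as we know, no finitely generated group, and indeed no metric space of bounded geometry, was known to embed coarsely into some $L_p$, $p<\infty$, but not into $L_2$. Expanders, as well as the relative expanders constructed by Arzhantseva and Tessera~\cite{AT1}, obstruct embeddings into all of these spaces simultaneously.

As in~\cite{AT2}, our group has an Abelian normal subgroup whose quotient has the Haagerup property. The quotient is a graphical small cancellation group built from Osajda's labelling~\cite{Osa}. In Section~\ref{sec:walls} we study its walls, following Wise~\cite{Wise} and Arzhantseva and Osajda~\cite{AO}. The distinction between $p=2$ and $p>2$ comes from the finite graphs of Section~\ref{sec:finite}. They carry $D$ circle-valued functions, each of which moves by $O(D^{-1/2})$ along an edge. Together these move by $O(D^{1/p-1/2})$ in $\ell_p^D$, so for $p>2$ they can be magnified by a large factor, while a Poincar\'e inequality rules out any such gain in Hilbert space. This is the scaling familiar from the metric cotype of Mendel and Naor~\cite{MN}, here realized in bounded degree. Theorem~\ref{thm:example} is proved in Section~\ref{sec:group}, and Section~\ref{sec:open} lists some remaining questions.

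\section{Random walks and cocycles of Kazhdan groups}\label{sec:T}

We write $\lesssim$ and $\gtrsim$ for inequalities that hold up to a positive constant factor. All $L_p$ spaces are over standard $\sigma$-finite measure spaces. We will use the Gaussian construction from the proof of~\cite[Lemma 2.3]{NP}: for every cocycle $f$ into a Hilbert space there is a cocycle $\widetilde f$ into $L_p$ with $\|\widetilde f(x)\|_p=\|f(x)\|$ for all $x$.

\begin{thm}\label{thm:walk}
Fix $2<p<\infty$. If $G$ has property (T), then there is $C=C(G,S,p)$ such that every cocycle $f:G\to L_p$ satisfies
\begin{equation}\label{eq:walk}
\E\|f(W_t)\|_p^p\le Ct\cdot\E\|f(W_1)\|_p^p\qquad\text{for all }t\in\N .
\end{equation}
If $G$ does not have property (T), then some cocycle $f:G\to L_p$ satisfies $\E\|f(W_t)\|_p^p\gtrsim t^{p/2}$.
\end{thm}

Let us first deduce the compression bound.

\begin{proof}[Proof of Theorem~\ref{thm:T}]
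An infinite subgroup $G_0\le G$ with property (T) is finitely generated and non-amenable. Let $W_t$ be a simple random walk on $G_0$. By Kesten's theorem, $\max_x\mathbb P[W_t=x]$ decays exponentially. Balls in $G$ grow at most exponentially, so $\E\, d_G(W_t,e)\gtrsim t$. If a cocycle on $G$ satisfied $\|f(x)\|_p\gtrsim|x|^\alpha$ with $\alpha p>1$, then Jensen's inequality would give $\E\|f(W_t)\|_p^p\gtrsim t^{\alpha p}$, contradicting~\eqref{eq:walk}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:walk}]
A group without property (T) has a nonzero cocycle $f$ into Hilbert space with $\E f(W_1)=0$; see~\cite{Sha} and the introduction of~\cite{LP}. The increments of $f(W_t)$ are then orthogonal, so $\E\|f(W_t)\|^2=t\,\E\|f(W_1)\|^2$. The cocycle $\widetilde f$ gives the second assertion.

Assume now that $G$ has property (T). There is $\kappa\in(0,1)$ such that in every unitary representation without nonzero invariant vectors, the average $P$ of the generators satisfies $\langle Pv,v\rangle\le(1-\kappa)\|v\|^2$. Let $\pi$ be the action on $L_p(\Omega,\mu)$ associated with $f$. By the Banach--Lamperti theorem (see~\cite{BFGM}) there is a non-singular action of $G$ on $\Omega$ such that $\pi(x)\phi=\e_x\cdot\pi_p(x)\phi$. Here $|\e_x|=1$, and for $q\ge1$ we write
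$$\pi_q(x)\phi=\Big(\frac{dx_*\mu}{d\mu}\Big)^{1/q}\phi\circ x^{-1}.$$
Split $\Omega$ into two invariant sets, one carrying no nonzero finite invariant measure that is absolutely continuous, and the other carrying an equivalent finite invariant measure. Both sides of~\eqref{eq:walk} are additive under this splitting, so we treat the two sets separately.

\medskip\noindent{\bf No finite invariant measure.} Put $P_q=\E\,\pi_q(W_1)$. The representation $\pi_2$ has no nonzero invariant vector $\phi$, since $|\phi|^2\mu$ would be invariant. As $P_2$ is self-adjoint and preserves positivity, $\|P_2\|\le1-\kappa$. Let $q=\frac p{p-1}$ and $\theta=\frac2p$, so that $\frac1q=(1-\theta)+\frac\theta2$. For $\phi\ge0$ we have
$\pi_q(s)\phi=(\pi_1(s)\phi^q)^{1-\theta}(\pi_2(s)\phi^{q/2})^\theta$.
H\"older's inequality, first on $S$ and then on $\Omega$, gives
\begin{equation}\label{eq:gap}
\|P_q\phi\|_q\le\|P_1\phi^q\|_1^{1-\theta}\,\|P_2\phi^{q/2}\|_2^\theta\le(1-\kappa)^\theta\|\phi\|_q .
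\end{equation}
Let $h=\max_{s\in S}|f(s)|$, $a_k=\pi_p(W_k)h$ and $\Sigma=\sum_{k\ge0}a_k$. By the cocycle identity, pointwise on $\Omega$,
$$|f(W_t)|^p\le\Big(\sum_{k<t}a_k\Big)^p\le p\sum_{k<t}a_k\Big(\sum_{j\ge k}a_j\Big)^{p-1}.$$
Apply $\pi_1(W_k^{-1})$, which preserves integrals, to the $k$th summand. Since $\{W_k^{-1}W_j\}_{j\ge k}$ is again a simple random walk, we obtain
\begin{equation}\label{eq:renew}
\E\|f(W_t)\|_p^p\le pt\int_\Omega h\,\E\big[\Sigma^{p-1}\big]\,d\mu\le pt\,\|h\|_p\,\big\|\E\,\Sigma^{p-1}\big\|_q .
\end{equation}
Note that $\E\, a_k^{p-1}=P_q^k(h^{p-1})$. The triangle inequality in $L_p(\mu;L_{p-1}(\mathbb P))$ and~\eqref{eq:gap} therefore yield
$$\big\|\E\,\Sigma^{p-1}\big\|_q^{\frac1{p-1}}\le\sum_{k\ge0}\big\|P_q^k(h^{p-1})\big\|_q^{\frac1{p-1}}\le\frac{\|h\|_p}{1-(1-\kappa)^{\theta/(p-1)}} .$$
Together with~\eqref{eq:renew} and $\|h\|_p^p\le|S|\,\E\|f(W_1)\|_p^p$, this proves~\eqref{eq:walk}.

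\medskip\noindent{\bf An equivalent finite invariant measure.} Here $f$ is known to be bounded (see~\cite{MS} and the references there); we include a proof to obtain a uniform constant. After a change of density, $\mu$ is an invariant probability measure, and $\pi$ acts isometrically on $L_2$ and on $L_\infty$. Let $\Pi$ be the orthogonal projection onto the invariant vectors, and let $Q=\frac12(I+\E\,\pi(W_1))$. Then $\|Q^k-\Pi\|_{2\to2}\le(1-\kappa/2)^k$. In particular $\Pi$ is a contraction of $L_\infty$, so the Riesz--Thorin theorem gives $\|Q^k-\Pi\|_{p\to p}\le2(1-\kappa/2)^{2k/p}$. By property (T), $f(x)=\pi(x)v-v$ for some $v\in L_2$ with $\Pi v=0$. Now
$$v=\sum_{k\ge0}(Q^k-\Pi)(v-Qv)=-\frac12\sum_{k\ge0}(Q^k-\Pi)\,\E f(W_1).$$
Hence $\sup_x\|f(x)\|_p\le2\|v\|_p\lesssim\|\E f(W_1)\|_p$, with a constant depending only on $\kappa$ and $p$.
\end{proof}

\section{Walls in graphical small cancellation groups}\label{sec:walls}

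A \emph{$1$-form} on a graph is an antisymmetric function $\eta$ on its oriented edges, and $\int_\gamma\eta$ is its sum along a path $\gamma$. Let $\{X_j\}$ be a countable family of finite connected graphs whose edges are oriented and labelled by letters from a finite alphabet, so that non-backtracking paths have reduced labels. We assume that there are integers $\ell_j\ge1$ with the following property.
\begin{itemize}
\item[(SC)] The girth of $X_j$ is finite and at least $100\ell_j$. If a non-backtracking path of length $\ell_j$ in $X_j$ has the same label as a path in $X_k$, then $j=k$ and the two paths differ by a label-preserving automorphism.
\end{itemize}
Let $H$ be the group generated by the alphabet, with the labels of closed paths in the $X_j$ as relators. A \emph{cell} of type $X_j$ is the image $C$ of a label-preserving map from $X_j$ to the Cayley graph of $H$. We write $\ell(C)=\ell_j$, and similarly for other parameters of $X_j$.

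Condition (SC) implies the small cancellation condition $Gr'(\frac16)$, and we use the following standard consequences; see~\cite[Section 2]{GS}.
\begin{itemize}
\item[(a)] The maps defining cells are isometric embeddings, and cells are convex. Thus, by (SC), distinct cells satisfy $\diam(C\cap C')<\ell(C)$.
\item[(b)] A simple cycle in the Cayley graph either lies in a cell or contains two edge-disjoint \emph{shells}. A shell is a path obtained from a simple cycle in some cell $C$ by deleting at most $3\ell(C)$ consecutive edges.
\item[(c)] If a $1$-form integrates to zero on all simple cycles of length at most $2L$ that lie in cells, then it integrates to zero on all closed paths of length at most $L$.
\end{itemize}
Statement (b) is Greendlinger's lemma, which follows by applying Strebel's curvature formula to a reduced diagram. Statement (c) follows from (b) by induction on the length, replacing a shell by the deleted path.

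An \emph{entry point} from a vertex $x$ into a cell $C$ is the first vertex in $C$ of some geodesic from $x$ to some vertex of $C$.

\begin{lem}\label{lem:entry}
Any two entry points from $x$ into $C$ are at distance less than $\ell(C)$.
\end{lem}

\begin{proof}
Let $\gamma,\gamma'$ be geodesics from $x$ that meet $C$ only at their endpoints $y\ne y'$. We may replace $x$ by their last common vertex. Together with a geodesic $\alpha\subseteq C$ from $y$ to $y'$ they then form a simple cycle. It suffices to show that $\alpha$ lies in a cell other than $C$. This is clear if the whole cycle lies in a cell. Otherwise the cycle contains a shell $\beta$, in a cell $C'$, which does not have $x$ as an interior vertex. The length of $\beta$ is at least $97\ell(C')$, and its ends are at distance at most $3\ell(C')$. We have $C'\ne C$, since otherwise $\beta\subseteq\alpha$ would be geodesic. If $\beta$ did not contain $\alpha$, it would consist of a geodesic and a subpath of $\alpha$ of length less than $\ell(C')$, so its length would be at most $5\ell(C')$. Hence $\alpha\subseteq C'$.
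\end{proof}

A \emph{wall system} is a partition of the edges of each cell $C$ into \emph{local walls}, such that distinct edges of a local wall are at distance at least $20\ell(C)$. Its \emph{walls} are the classes of the equivalence relation that these partitions generate on the edges of the Cayley graph. Any two distinct edges of a wall are joined by a \emph{chain} $\ed_0,C_1,\ed_1,\ldots,C_k,\ed_k$. This means that $k\ge1$, that $\ed_{i-1}\ne\ed_i$ lie in a local wall of $C_i$, and that $C_i\ne C_{i+1}$. Write $\delta_i=d_H(\ed_{i-1},\ed_i)$.

\begin{lem}\label{lem:chain}
Given a chain, let $x$ be an endpoint of $\ed_0$ and $y$ an endpoint of $\ed_k$. Then:
\begin{enumerate}
\item[(i)] every geodesic from $x$ to $y$ ends with a segment in $C_k$ of length at least $\delta_k-2\ell(C_k)$;
\item[(ii)] $d_H(x,y)\ge\frac12\sum_{i=1}^k\delta_i$;
\item[(iii)] if a cell $C\ne C_k$ contains $\ed_k$, then every entry point from $x$ into $C$ is within $2\ell(C)$ of $y$.
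\end{enumerate}
\end{lem}

\begin{proof}
We use induction on $k$. The point at which a geodesic from $x$ to $y$ enters $C_k$ is within $2\ell(C_k)$ of an endpoint $y'$ of $\ed_{k-1}$. This is trivial for $k=1$, and follows from (iii) for the shorter chain if $k>1$. It gives (i), and also $d_H(x,y)\ge d_H(x,y')+\delta_k-4\ell(C_k)$, whence (ii). By convexity the geodesic meets $C$ in a final segment. This segment cannot contain the one in (i), which is longer than $\ell(C_k)$. So it lies in $C\cap C_k$ and has length less than $\ell(C)$. Now (iii) follows from Lemma~\ref{lem:entry}.
\end{proof}

We record two consequences.
\begin{itemize}
\item[(d)] The incidence graph between edges and pairs (cell, local wall of that cell) is a forest.
\item[(e)] A wall contains at most one local wall of any given cell $C$.
\end{itemize}
Indeed, a cycle in the incidence graph would be a chain with $\ed_0=\ed_k$, contradicting (ii). A shortest chain between two different local walls of $C$ would have $C_k\ne C$, and then (i) would contradict (a).

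The \emph{$\Z_3$-homology cover} of a finite connected graph $Z$ is the cover defined by the kernel of $\pi_1(Z)\to H_1(Z;\Z_3)$. Two paths in the cover with the same start have the same end if and only if their projections define the same $1$-chain mod $3$. Homology covers were used for embedding problems in~\cite{AGS,Ost,Khu}. The next proposition is a variant of the linear separation theorem of~\cite{AO}.

\begin{prop}\label{prop:hilbert}
Suppose that each $X_j$ is the $\Z_3$-homology cover of a graph $Z_j$ of girth $g_j$, and that label-preserving automorphisms of $X_j$ descend to $Z_j$. Put $\Lambda_j=3+2\diam(Z_j)/g_j$, and let $B_j$ be the largest number of edges of $X_j$ that meet a ball of radius $2\ell_j$. Assume that
\begin{equation}\label{eq:lacunary}
g_j\ge100\Lambda_jB_j\qquad\text{and}\qquad\Lambda_j\le\log g_j .
\end{equation}
Then there is a cocycle $f_0$ from $H$ to Hilbert space with $\|f_0(h)\|^2\gtrsim|h|/\log(2+|h|)$.
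\end{prop}

\begin{proof}
Take as local walls the preimages of the edges of $Z_j$. Their edges are at mutual distance at least $g_j-1$, so this is an $H$-invariant wall system. For a wall $w$, the signed number of crossings of $w$ by a closed path in a cell vanishes mod $3$. The same therefore holds for all closed paths, so counting crossings defines a function $H\to\Z_3$, up to an additive constant. Say that $w$ \emph{separates} two points if this function differs on them. The number $d_\W(x,y)$ of separating walls is a finite, left-invariant kernel of negative type. Hence $d_\W(e,h)=\|f_0(h)\|^2$ for some cocycle $f_0$.

Suppose that two vertices $u,u'$ of a cell $C$ of type $X_j$ are separated by $N$ local walls of $C$. We claim that
\begin{equation}\label{eq:incell}
d_H(u,u')\le\Lambda_j N .
\end{equation}
A path from $u$ to $u'$ in $C$ projects to a mod $3$ chain in $Z_j$ whose support has $N$ edges. This chain is the sum of a simple (possibly trivial) path inside the support and a mod $3$ cycle. By Tutte's theorem on flows, the cycle lifts to an integer circulation with values in $\{-2,\ldots,2\}$ and the same support. That support has at most $N/g_j$ components. Visit each component, follow an Euler tour of the circulation on it, and return; then follow the simple path. This walk has the required chain and length at most $3N+2\diam(Z_j)N/g_j$, proving~\eqref{eq:incell}.

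Let $\gamma$ be a geodesic from $e$ to $h$. Call a cell $C$ \emph{long} if the segment $\gamma\cap C$ has length at least $g(C)/2$. If an edge of $\gamma$ lies in no long cell, then by Lemma~\ref{lem:chain}(i) its wall contains no other edge of $\gamma$, and so separates $e$ from $h$.

Now let $C$ be long, and let $u,u'$ be the ends of $\gamma\cap C$. From the local walls of $C$ that separate $u$ and $u'$, discard the at most $2B(C)$ that come within $2\ell(C)$ of $u$ or $u'$. By~\eqref{eq:lacunary} and~\eqref{eq:incell}, at least $d_H(u,u')/(2\Lambda(C))$ remain. Let $w$ be one of them. The wall containing $w$ has no edge on $\gamma$ outside $C$. Otherwise a shortest chain from such an edge to $w$ would have $C_k\ne C$, and Lemma~\ref{lem:chain}(iii) would place $u$ or $u'$ within $2\ell(C)$ of $w$. By (e), this wall therefore separates $e$ from $h$.

By (a), an edge of $\gamma$ lies in at most two long cells, so no wall has been counted more than twice. Since long cells satisfy $\Lambda(C)\le\log(2|h|)$, the proposition follows.
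\end{proof}

\section{A Poincar\'e inequality for central extensions}\label{sec:finite}

Fix a free subgroup $F\le SL_2(\Z)$ with basis $a,b,c$. Cayley graphs of quotients of $F$ are taken with respect to this basis, and a \emph{$c$-edge} is an edge $(y,yc)$. By strong approximation and the theorem of Bourgain, Gamburd and Sarnak~\cite{BGS} (see also~\cite{BV}), if $q$ is a product of distinct sufficiently large primes then $a,b$ generate $SL_2(\Z/q\Z)$, with a spectral gap bounded below independently of $q$. In particular, its diameter with respect to $a,b$ is $O(\log q)$. All primes below are assumed to be this large. Since the entries of a word grow at most exponentially with its length, the Cayley graph of $PSL_2(\F_q)$ has girth $\gtrsim\log q$.

An \emph{orientation} of a set of edges is a $1$-form that equals $\pm1$ on these edges and vanishes elsewhere. It is \emph{exact} if it is the differential of a $\{0,1\}$-valued function.

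\begin{prop}\label{prop:finite}
Fix a prime $r$, an even integer $m\ge4$ and $L\ge1$, and put $D=m^2$. There is a finite index normal subgroup $R$ of $F$, contained in the kernel of $F\to SL_2(\F_r)$, and a surjective homomorphism $\chi$ from $K=R^3[R,R]$ to $\Z_2^D$, invariant under conjugation by $F$, with the following properties. Let $Z,X,Y$ be the Cayley graphs of $F/R$, $F/K$ and $F/\ker\chi$. Thus $X$ is the $\Z_3$-homology cover of $Z$, and $\chi$ is defined on closed paths of $X$.
\begin{enumerate}
\item[(i)] The girth $g$ of $Z$ and $\Lambda=3+2\diam(Z)/g$ satisfy $g\ge L\Lambda$ and $\Lambda\le\log g$.
\item[(ii)] For each $i\le D$ the $c$-edges of $X$ are partitioned into \emph{$i$-walls}, each consisting of edges at mutual distance at least $L$. Every $i$-wall $w$ has an exact orientation, and also a \emph{twisted} orientation $\eta_w$, such that for every closed path $\gamma$ and all signs $\e_w$,
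\begin{equation}\label{eq:holonomy}
\exp\Big(\frac{\pi\im}m\int_\gamma\sum_w\e_w\eta_w\Big)=(-1)^{\chi(\gamma)_i}.
\end{equation}
Left translations permute the $i$-walls, and preserve both orientations up to a sign on each wall.
\item[(iii)] Let $\tau_1,\ldots,\tau_D$ be the standard basis of the central subgroup $K/\ker\chi\cong\Z_2^D$. Every map $\phi$ from $Y$ to a Hilbert space satisfies, with a constant independent of $r,m,L$,
\begin{equation}\label{eq:poincare}
\frac1D\sum_{i=1}^D\sum_{y\in Y}\|\phi(y\tau_i)-\phi(y)\|^2\lesssim\sum_{s\in\{a,b,c\}}\sum_{y\in Y}\|\phi(ys)-\phi(y)\|^2 .
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
Choose distinct primes $q_1,\ldots,q_D>r$ such that the Cayley graph of each $PSL_2(\F_{q_i})$ has girth at least $L+1$. Let $r'$ be a still larger prime, to be chosen below. Put
$$\Gamma_i=SL_2(\F_{q_i}),\qquad\Gamma=SL_2(\F_r)\times SL_2(\F_{r'})\times\Gamma_1\times\cdots\times\Gamma_D .$$
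Let $V_i$ be the Abelian group generated by symbols $[x]_i$, $x\in\Gamma_i$, subject to $[-x]_i=-[x]_i$. Let $V_i^0$ be the index two subgroup on which the sum of the coefficients is even. Define $U_i=V_i/mV_i^0$ and $U=\bigoplus_iU_i$, with $\Gamma$ acting by left translation. The element $\tau_i=m[x]_i\in U_i$ has order two and does not depend on $x$. Thus $A=\langle\tau_1,\ldots,\tau_D\rangle\cong\Z_2^D$ is central in $U\rtimes\Gamma$. With $u_0=\sum_i[1]_i$, define $\psi:F\to U\rtimes\Gamma$ by
$$\psi(a)=(0,a),\qquad\psi(b)=(0,b),\qquad\psi(c)=(u_0,c).$$
Since $a,b$ generate $\Gamma$, the image of $\psi$ is $U'\rtimes\Gamma$, where $U'$ is generated by the orbit of $u_0$. Subtracting from $u_0$ its translate by $-1\in\Gamma_i$ gives $2[1]_i\in U'$, and so $A\subseteq U'$. Let $R=\psi^{-1}(A)$ and $\chi=\psi|_K$. Cubing is the identity map on $A$, so $\chi$ is onto $A$.

\medskip\noindent{\bf Proof of (i).} Every element of $U'$ is a sum of at most $|U|$ translates of $u_0$, so $\diam(Z)\lesssim|U|\log|\Gamma|$. Also $g\gtrsim\log r'$. Since $U$ does not depend on $r'$, the quantity $\Lambda$ stays bounded as $r'\to\infty$, and it suffices to take $r'$ large.

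\medskip\noindent{\bf Proof of (ii).} Write $y_i$ for the image in $\Gamma_i$ of a vertex $y$ of $X$. For each pair $\{x,-x\}\subseteq\Gamma_i$, let $w$ consist of the edges $(y,yc)$ with $y_i=\pm x$, and let $\eta_w$ equal $1$ on those with $y_i=x$ and $-1$ on those with $y_i=-x$. The set $w$ is the preimage of an edge of the Cayley graph of $PSL_2(\F_{q_i})$, which gives the separation.

For a closed path $\gamma$, add up $\pm[y_i]_i\in V_i$ over its $c$-edges $(y,yc)$, with signs given by the direction of traversal. The coefficient of $[x]_i$ in this sum is $\int_\gamma\eta_w$, and the image of the sum in $U_i$ is $\chi(\gamma)_i\tau_i$. Hence the numbers $\frac1m\int_\gamma\eta_w$ are integers whose sum has parity $\chi(\gamma)_i$. This is~\eqref{eq:holonomy}. Since $m$ is even, it also follows that every closed path crosses $w$ an even number of times. So $w$ has an exact orientation, unique up to sign. The invariance under translations is clear.

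\medskip\noindent{\bf Proof of (iii).} We may assume that $\phi$ is complex-valued. Denote the right side of~\eqref{eq:poincare} by $\mathcal E(\phi)$. The group $T=\ker\psi/\ker\chi$ embeds in $R/K$, so it is an elementary Abelian $3$-group. Both sides of~\eqref{eq:poincare} are invariant under left translation by the Abelian group $T\times A$. We may therefore assume that $\phi$ transforms by a character of $T\times A$. Let $I$ be the set of $i$ for which this character equals $-1$ at $\tau_i$. We must prove that
\begin{equation}\label{eq:twistedgap}
\mathcal E(\phi)\gtrsim\frac{|I|}D\|\phi\|_2^2 .
\end{equation}

The map $\rho e^{\im t}\mapsto\rho e^{3\im t}$ of the complex plane is $3$-Lipschitz, odd, and preserves modulus. Composing $\phi$ with it makes $\phi$ invariant under $T$, and increases $\mathcal E$ by a factor of at most $9$. So it suffices to prove~\eqref{eq:twistedgap} for functions on $\psi(F)$ that change sign under each $\tau_i$, $i\in I$. Extend such a function by zero to $U\rtimes\Gamma$, and decompose it under left translation by $U$. This reduces us to $\phi(u,x)=\xi(u)\phi_0(x)$, where $\xi$ is a character of $U$ with $\xi(\tau_i)=-1$ for $i\in I$. Normalizing the counting measures to be probability measures, we have
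$$\mathcal E(\phi)=\|\phi_0(\cdot\,a)-\phi_0\|_2^2+\|\phi_0(\cdot\,b)-\phi_0\|_2^2+\|\vartheta\,\phi_0(\cdot\,c)-\phi_0\|_2^2,
\qquad\text{where }\ \vartheta(x)=\prod_{i=1}^D\xi([x_i]_i).$$

For uniform $x\in\Gamma$ the factors of $\vartheta(x)$ are independent, and their means are real because $[-x]_i=-[x]_i$. For $i\in I$ the $i$th factor is an $m$th root of $-1$. As $m$ is even, its real part is at most $\cos(\pi/m)$ in absolute value. Recalling that $D=m^2$, we get
$$\|\vartheta-1\|_2^2\ge2-2\cos(\pi/m)^{|I|}\gtrsim\frac{|I|}D .$$
Let $\lambda$ be the mean of $\phi_0$. The spectral gap for $a,b$ gives $\|\phi_0-\lambda\|_2^2\lesssim\mathcal E(\phi)$. Therefore
$$|\lambda|\,\|\vartheta-1\|_2\le\|\vartheta\,\phi_0(\cdot\,c)-\phi_0\|_2+2\|\phi_0-\lambda\|_2\lesssim\sqrt{\mathcal E(\phi)} .$$
Since $\|\phi\|_2^2=|\lambda|^2+\|\phi_0-\lambda\|_2^2$, inequality~\eqref{eq:twistedgap} follows.
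\end{proof}

\begin{remark}
The last step is the mechanism behind the expansion of semidirect products in the work of Alon, Lubotzky and Wigderson~\cite{ALW}. The homology cover is taken mod $3$ so that its characters can be removed without disturbing those of $A$.
\end{remark}

\section{Large $L_p$ compression need not imply Hilbertian embeddability}\label{sec:group}

In this section we prove Theorem~\ref{thm:example}. For $n\ge3$ set
$$m_n=2^{n^3},\qquad D_n=m_n^2,\qquad N_n=3^{n^2}.$$
The group $G$ will be an extension of a small cancellation group $H$ with two families of relators. The first family produces the Poincar\'e inequalities. The second makes the elements of the kernel short, which is needed to reach the exponent $\frac12$.

\medskip\noindent{\bf The group $H$.} Osajda~\cite[Theorem 2.7]{Osa} proved the following. A sequence of finite connected graphs of bounded degree, with girth tending to infinity and diameter $O(\mathrm{girth})$, has a subsequence $\{\Theta_n\}$ with a reduced labelling by a finite alphabet such that the label of any non-backtracking path of length $\ell_n:=\mathrm{girth}(\Theta_n)$ in $\Theta_n$ occurs on no other path in the subsequence. Apply this to obtain labelled Cayley graphs $\Theta_n$ of groups $SL_2(\F_{r_n})$, $n\ge3$. Refine the alphabet, which we call $S_0$, so that the label of an oriented edge also determines the corresponding element of $\{a,b,c\}^{\pm1}$. It then makes sense to speak of $c$-edges in any labelled graph.

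Apply Proposition~\ref{prop:finite} with $r=r_n$, $m=m_n$ and $L=100(6^{2\ell_n+2}+D_n)$, obtaining $\chi_n,Z_n,X_n,Y_n$. Pull the labelling of $\Theta_n$ back to these graphs, as in~\cite{Osa2}. Since $X_n\to\Theta_n$ is a regular cover, (SC) holds for $X_n$. Label-preserving automorphisms of $X_n$ are left translations, and~\eqref{eq:lacunary} follows from Proposition~\ref{prop:finite}(i).

Add seven new letters $v,\sigma,\rho,t_0,t_1,t_2,t_3$, and define
$$\lambda_n=\sigma^{-2^n}\rho\,\sigma^{2^n},\qquad\zeta_n=v\lambda_nv^{-1}\lambda_n^{-1}.$$
Let $X_n'$ be the cycle labelled $\zeta_n^{N_n}$. It is the $\Z_3$-homology cover of the cycle labelled $\zeta_n^{N_n/3}$. An occurrence of $v\sigma^{-2^n}\rho$ in these cycles determines $n$, the direction of reading, and the position modulo the period. So (SC) holds with $\ell_n'=2|\zeta_n|$. Here $\Lambda\le4$, $B\le9|\zeta_n|$ and $g\ge3^8|\zeta_n|$, so~\eqref{eq:lacunary} holds too. Let $H$ be the group defined by all the $X_n$ and $X_n'$ over the enlarged alphabet. Proposition~\ref{prop:hilbert} applies to $H$.

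\medskip\noindent{\bf A permutation action.} Let $I_n$, $n\ge3$, be disjoint sets with $|I_n|=2D_n$. Fix two-to-one maps $\iota:I_n\to\{1,\ldots,D_n\}$, and let $I=\bigcup_nI_n$. The letters act on each $I_n$ as follows.
\begin{itemize}
\item The letters of $S_0$ and the letter $v$ act trivially.
\item Fix $*\in I_n$ and a tree on $I_n\setminus\{*\}$ of maximal degree $3$ and diameter $O(\log D_n)$. The letters $t_1,t_2,t_3$ act as the involutions given by a proper edge colouring of the tree, and $t_0$ transposes $*$ with another point. Thus every transposition of $I_n$ is induced by a word of length $O(\log D_n)$.
\item Choose $2^{n+1}+1$ disjoint blocks of size $N_n$, two of which are called $J_n$ and $J_n'$. The letter $\sigma$ cyclically permutes the blocks other than $J_n'$, and $\rho$ exchanges $\sigma^{2^n}J_n$ with $J_n'$. Each of them fixes all remaining points.
\end{itemize}
All relators act trivially, so $H$ acts on $I$. Since $2^n\not\equiv2^k\pmod{2^{k+1}}$ for $k\ne n$,
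\begin{equation}\label{eq:blocks}
\lambda_nJ_n=J_n',\qquad\text{and}\qquad\lambda_nJ_k=J_k\quad\text{for }k\ne n .
\end{equation}

\medskip\noindent{\bf Random $1$-forms.} For $i\in I_n$ define a wall system $\W_i$ as follows. In a cell of type $X_n$, the point $h^{-1}i$ is the same for all vertices $h$ of the cell; use the $\iota(h^{-1}i)$-walls, with their twisted orientations. In a cell of type $X_k$, $k\ne n$, use the $1$-walls, with their exact orientations. Edges other than $c$-edges are singleton walls, and we ignore them.

By (d), every wall $w$ of $\W_i$ has an orientation $\eta_w$, unique up to sign, whose restriction to each of its local walls is $\pm$ the prescribed one. Let $\Omega_i$ be the probability space of the forms $\omega=\sum_w\e_w\eta_w$, where the $\e_w$ are independent uniform signs. Translation by $h\in H$ takes $\W_i$ to $\W_{hi}$, and takes $\Omega_i$ to $\Omega_{hi}$ preserving the measure. Thus $H$ acts in a measure-preserving way on the disjoint unions
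$$\Omega^n=\bigsqcup_{i\in I_n}\Omega_i,\qquad\Omega=\bigsqcup_{n\ge3}\Omega^n ,$$
in which each $\Omega_i$ has mass one. For $i\in I_n$ let $\nu_i$ be the $1$-form that equals $1$ on the edges $(h,hv)$ with $i\in hJ_n$ and vanishes on all other edges. Translation by $h$ takes $\nu_i$ to $\nu_{hi}$.

\medskip\noindent{\bf The group $G$.} For a word $x$, let $\bar x$ be its value in $H$, and let $\gamma_x$ be the path from $e$ that it labels. Define a unimodular function $u_x$ on $\Omega$ by
$$u_x(i,\omega)=\exp\Big(\frac{\pi\im}{m_n}\int_{\gamma_x}\omega+\frac{\pi\im}{N_n}\int_{\gamma_x}\nu_i\Big),\qquad i\in I_n,\ \omega\in\Omega_i .$$
Then $u_{xy}=u_x\cdot(u_y\circ\bar x^{-1})$. So $x\mapsto(u_x,\bar x)$ is a homomorphism from the free group on our alphabet to the semidirect product of the group of unimodular functions with $H$. We define $G$ to be its image, and write $g=(u_g,\bar g)$ for $g\in G$.

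Identify a finite set $z\subseteq I$ with the function that equals $-1$ on $\bigcup_{i\in z}\Omega_i$ and $1$ elsewhere. If $x$ labels a closed path $\gamma$ of $X_n$, regard $\chi_n(\gamma)$ as a subset of $\{1,\ldots,D_n\}$. By~\eqref{eq:holonomy}, exactness, and~\eqref{eq:blocks}, the following identities hold in $G$:
\begin{equation}\label{eq:relators}
x=\iota^{-1}(\chi_n(\gamma))\subseteq I_n,\qquad\qquad\zeta_n^{N_n}=J_n\cup J_n' .
\end{equation}
Conjugation by $g$ takes a set $z$ to $\bar gz$. The kernel of $G\to H$ is normally generated by the elements in~\eqref{eq:relators}. It therefore consists of finite sets that meet each $I_n$ in an even number of points.

\begin{lem}\label{lem:noembed}
$G$ has no coarse embedding into Hilbert space.
\end{lem}

\begin{proof}
By~\eqref{eq:relators}, labels of closed paths in $Y_n$ are trivial in $G$. So there is a label-preserving map $j_n:Y_n\to G$, and it satisfies $j_n(y\tau_i)=j_n(y)z_{n,i}$, where $z_{n,i}=\iota^{-1}(\{i\})\subseteq I_n$. Let $\phi$ be a $1$-Lipschitz map from $G$ to Hilbert space. Applying~\eqref{eq:poincare} to $\phi\circ j_n$, we find for each $n$ some $g\in G$ and some $i$ with $\|\phi(gz_{n,i})-\phi(g)\|\lesssim1$. The elements $z_{n,i}$ are all distinct, so $\min_i|z_{n,i}|\to\infty$. Hence $\phi$ is not a coarse embedding.
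\end{proof}

The lower bound on $\alpha_p^\#(G)$ requires two more lemmas.

\begin{lem}\label{lem:short}
Every $z\subseteq I_n$ of even cardinality $k$ belongs to $G$ and has word length $\lesssim2^n(k+N_n)$.
\end{lem}

\begin{proof}
By~\eqref{eq:relators}, $J_n\cup J_n'$ has length $\lesssim2^nN_n$. Any other subset of $I_n$ of size $2N_n$ is obtained from it by at most $2N_n$ transpositions, so it has length $\lesssim(2^n+\log D_n)N_n\lesssim2^nN_n$. A set of even size at most $4N_n$ is the symmetric difference of two sets of size $2N_n$, and $z$ is a disjoint union of at most $1+k/(4N_n)$ such sets.
\end{proof}

\begin{lem}\label{lem:positive}
If $i\in I_n$ and $\gamma$ is a geodesic in $H$ of length at most $D_n$, then
$$\int_{\Omega_i}\exp\Big(\frac{\pi\im}{m_n}\int_\gamma\omega\Big)\,d\omega\ge0 .$$
\end{lem}

\begin{proof}
The integral equals $\prod_w\cos\big(\frac\pi{m_n}\int_\gamma\eta_w\big)$, so it suffices to show that $|\int_\gamma\eta_w|\le2$ for each wall $w$ of $\W_i$. We may assume that $\gamma$ contains at least two edges of $w$. Join the first of them to the last by a chain $\ed_0,C_1,\ldots,C_k,\ed_k$. Lemma~\ref{lem:chain}(ii) gives $\sum_j\delta_j\le2D_n$. By our choice of $L$, no $C_j$ has type $X_n$. So, by (e), the restriction of $\eta_w$ to $C_j$ is the differential of a $\{0,1\}$-valued function.

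Orient each $\ed_j$ so that $\eta_w(\ed_j)=1$, and let $y_j$ be its tail. The function just mentioned vanishes at both $y_{j-1}$ and $y_j$. Concatenating geodesics between these points gives a path from $y_0$ to $y_k$, of length at most $3D_n$, on which $\eta_w$ integrates to zero. Together with the part of $\gamma$ between $y_0$ and $y_k$, it forms a closed path of length at most $4D_n$. Cells of type $X_n$ have girth greater than $8D_n$, and $\eta_w$ integrates to zero on cycles in all other cells. By (c), the integral of $\eta_w$ on this part of $\gamma$ vanishes. The rest of $\gamma$ contains at most two edges of $w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Fix $2<p<\infty$. Amenable groups embed coarsely into Hilbert space, so $G$ is non-amenable by Lemma~\ref{lem:noembed}, and~\eqref{eq:NP} gives $\alpha_p^\#(G)\le\frac12$.

For every $q\ge2$, the formula $\pi(g)\phi=u_g\cdot(\phi\circ\bar g^{-1})$ defines an isometric action on $L_q(\Omega^n)$, and $g\mapsto u_g-1$ is a cocycle for it. Each letter $s$ satisfies
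$$\|u_s-1\|_{L_q(\Omega^n)}^q\le2D_n\Big(\frac\pi{m_n}\Big)^q+N_n\Big(\frac\pi{N_n}\Big)^q\lesssim D_n^{1-q/2}+N_n^{1-q}.$$
For $q=2$ this is bounded, while $\sum_nN_n^{p/2}\big(D_n^{1-p/2}+N_n^{1-p}\big)<\infty$ because $p>2$. We therefore have cocycles
$$f_1(g)=\bigoplus_n\frac1n\,(u_g-1)|_{\Omega^n}\in L_2(\Omega),\qquad
f_2(g)=\bigoplus_n\sqrt{N_n}\,(u_g-1)|_{\Omega^n}\in L_p(\Omega).$$
(For real scalars, embed complex $L_p(\Omega)$ equivariantly into real $L_p(\Omega\times\mathbb T)$ by sending $\phi$ to the function $(\omega,t)\mapsto\mathrm{Re}(t\phi(\omega))$.) Let $f_0$ be the cocycle of Proposition~\ref{prop:hilbert}, pulled back to $G$. By the Gaussian construction, there is a cocycle $f:G\to L_p$ with
$$\|f(g)\|_p\gtrsim\|f_0(g)\|+\|f_1(g)\|_2+\|f_2(g)\|_p .$$

Fix $\e>0$ and $g\in G\setminus\{e\}$. Let $x$ be a shortest word representing $\bar g$ in $H$, and write $g=zx$ with $z$ in the kernel. Let $k_n$ be the cardinality of $z\cap I_n$, and put $M=\max\{k_n+N_n:\ k_n>0\}$, with $M=0$ if $z$ is empty. Every $n$ with $k_n>0$ satisfies $3^{n^2}\le M$. Lemma~\ref{lem:short} thus gives
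\begin{equation}\label{eq:length}
|g|\lesssim|\bar g|+M^{1+\e},
\end{equation}
where from now on constants may depend on $\e$ and $p$. If $|\bar g|\ge M/8$, then $|g|\lesssim|\bar g|^{1+\e}$, and Proposition~\ref{prop:hilbert} gives
\begin{equation}\label{eq:goal}
\|f(g)\|_p\gtrsim|g|^{\frac{1-\e}{2(1+\e)}} .
\end{equation}

Suppose that $|\bar g|<M/8$, and let $n$ attain the maximum defining $M$. Then $|\bar g|\le D_n$. For $i\in I_n$ put $\theta_i=\frac\pi{N_n}\int_{\gamma_x}\nu_i$. Each edge of $\gamma_x$ contributes to $\theta_i$ for at most $\min\{k_n,N_n\}$ indices $i\in z\cap I_n$. Hence
$$\frac1{k_n}\sum_{i\in z\cap I_n}|\theta_i|\le\frac{\pi|\bar g|}{\max\{k_n,N_n\}}\le\frac{2\pi|\bar g|}M\le\frac\pi4 .$$
So at least $k_n/2$ of these indices satisfy $|\theta_i|\le\pi/2$. For each of them $u_g=-u_x$ on $\Omega_i$, and Lemma~\ref{lem:positive} gives $\mathrm{Re}\int_{\Omega_i}u_g\le0$. Equivalently, $\int_{\Omega_i}|u_g-1|^2\ge2$. It follows that
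$$\|f_1(g)\|_2\ge\frac{\sqrt{k_n}}n\qquad\text{and}\qquad\|f_2(g)\|_p\ge\sqrt{N_n}.$$
Therefore $\|f(g)\|_p\gtrsim\sqrt{M/\log M}$, and~\eqref{eq:length} again yields~\eqref{eq:goal}. Letting $\e\to0$, we conclude that $\alpha_p^\#(G)\ge\frac12$.
\end{proof}

\section{Discussion and open problems}\label{sec:open}

Theorem~\ref{thm:walk} identifies exactly the groups that satisfy the linear moment bound~\eqref{eq:walk}. We have no comparable description of the groups with $\alpha_p^\#(G)\le\frac1p$. Theorem~\ref{thm:example} shows that this bound does not follow from the failure of the Haagerup property, or even of coarse embeddability into Hilbert space. However, the obstruction~\eqref{eq:poincare} is an average over many group elements, so the following case is not settled by our arguments.

\begin{ques}
Suppose that $G$ has property (T) relative to an infinite subgroup. Must $\alpha_p^\#(G)\le\frac1p$ hold for all $p>2$?
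\end{ques}

Our construction uses infinitely many relators, and the proof of~\eqref{eq:poincare} relies on orthogonality. This leaves two further questions.

\begin{ques}
Can the group in Theorem~\ref{thm:example} be finitely presented?
\end{ques}

\begin{ques}
Given $2<q<\infty$, is there a finitely generated group with $\alpha_p^\#(G)=\frac12$ for all $p>q$ that has no coarse embedding into $L_q$?
\end{ques}

\end{document}
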